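# Non-vanishing for open symplectic four-manifolds and Gompf's irreducibility conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the non-vanishing theorem for closed symplectic four-manifolds to open symplectic four-manifolds of bounded geometry whose symplectic class annihilates the radical of the intersection form. Applying this to infinite covers, we strengthen the indecomposability theorem of Ozsváth and Szabó. If a closed symplectic four-manifold is split along an L-space, then one piece is negative definite and its fundamental group is normally generated by that of its boundary. In particular, every minimal closed symplectic four-manifold is irreducible, with no hypothesis on its fundamental group.

## 1. Introduction

Floer homology has $\mathbb Z/2$ coefficients throughout. An *L-space* is a rational homology three-sphere with $HF_{\rm red}=0$.

### Known results

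Ozsváth and Szabó [OS1, Theorem 1.1] proved that for a closed symplectic four-manifold with $b^+>1$, their invariant is $\pm1$ on the canonical spin$^c$ structure $\mathfrak s_\omega$. Moreover, $\mathfrak s_\omega$ uniquely minimizes $c_1\cdot[\omega]$ among structures with non-zero invariant. The Seiberg–Witten version is due to Taubes [T1, T2]. Kronheimer and Mrowka [KM1] extended it to asymptotically flat ends, such as cones on contact manifolds. This does not apply to general infinite covers of closed manifolds.

These theorems restrict the splittings of a closed symplectic four-manifold $X$.

* If $X=X_1\cup_YX_2$ and $Y$ belongs to a certain class of plumbings, then some $X_i$ has $b^+=0$ [OS1, Theorem 1.4]. The same proof works for every L-space; see [M, Theorem 1.2]. Symplectic fillings of L-spaces have $b^+=0$ [OS2, Theorem 1.4].
* If $X=X_1\#X_2$, then one summand is negative definite and its fundamental group has no non-trivial *finite* quotient (Kotschick–Morgan–Taubes [KMT]).
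* If $X$ is also minimal, that summand is an integral homology sphere (Kotschick [K] for $b^+>1$, Hamilton–Kotschick [HK] for $b^+=1$).

Gompf [G] conjectured that a minimal $X$ is *irreducible*: in every smooth connected sum decomposition, one summand is a homotopy sphere. The results above prove this when $\pi_1(X)$ is residually finite. As Kotschick points out [K, §3], they do not exclude a summand such as a homology sphere $\Sigma$ whose fundamental group is Higman's infinite group without non-trivial finite quotients.

### New results

A symplectic manifold $(M,\omega)$ has *bounded geometry* if it has a compatible almost complex structure $J$ such that the metric $g=\omega(\cdot,J\cdot)$ is complete with positive injectivity radius, and the curvature, $J$, and all their covariant derivatives are bounded. Every cover of a closed symplectic manifold has bounded geometry. We use one further hypothesis, which is automatic for closed manifolds:

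**(H)** If $z\in H_2(M;\mathbb R)$ satisfies $z\cdot x=0$ for all $x\in H_2(M;\mathbb R)$, then $\langle[\omega],z\rangle=0$.

**Theorem A.** *Let $(M,\omega)$ be a connected non-compact symplectic four-manifold of bounded geometry satisfying (H). Fix $J$ and a sufficiently large rescaling of $\omega$. Counting monopoles for $\mathfrak s_\omega+e$ that are asymptotic to the canonical solution defines a function*
$$SW_M:H^2_c(M;\mathbb Z)\to\mathbb Z/2,$$
*which is unchanged by compactly supported changes of metric and perturbation. It satisfies $SW_M(0)=1$. If $SW_M(e)\ne0$, then $e\cdot[\omega]\ge0$, with equality only for $e=0$.*

**Theorem B.** *Let $M$ be as in Theorem A. Let $W\subset M$ be a compact connected four-dimensional submanifold with $b^+(W)>0$ whose boundary $Y$ is a rational homology sphere. Then $HF_{\rm red}(Y,\mathfrak s_\omega|_Y)\neq0$.*

**Theorem C.** *Let $X=X_1\cup_YX_2$ be a closed connected symplectic four-manifold, smoothly split along an L-space, with $b^+(X_1)>0$. Then $X_2$ is negative definite and $\pi_1(X_2)$ is normally generated by the image of $\pi_1(Y)$.*

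The assertion about $\pi_1$ is the new part. It applies in particular to every rational homology sphere in [OS1, Theorem 1.4].

**Corollary D.** *In every smooth connected sum decomposition of a closed symplectic four-manifold, one summand is homeomorphic to $S^4\#k\overline{\mathbb{CP}}{}^2$ for some $k\geq0$. Every minimal closed symplectic four-manifold is irreducible.*

For example, $K3\#\Sigma$ is not symplectic.

**Corollary E.** *Let $V$ be a connected weak symplectic filling of a contact L-space $Y$. Then the image of $\pi_1(Y)$ normally generates $\pi_1(V)$. If $V$ is a Liouville filling, then $\pi_1(Y)\to\pi_1(V)$ is surjective.*

Theorem A extends the Seiberg–Witten form of the non-vanishing theorem. We do not construct a holomorphic triangle invariant for open manifolds.

The analytic framework follows [KM1], the basic integration by parts goes back to Taubes, and the use of covers follows [KMT]. The new difficulty is that a monopole can lose energy at infinity. This happens on $T^2\times\mathbb R^2$, where a vortex can be translated in the plane. Proposition 3.4 shows that (H) prevents it. The proof of Corollary D does not use the Floer theory of §6.

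## 2. The equations

### Configurations

Define the tensor $N:\Lambda^{1,0}\to\Lambda^{0,2}$ by $N\xi=-(d\xi)^{0,2}$. Multiply $\omega$ and $g$ by a large constant so that $|N|\le\frac14$ and the injectivity radius exceeds $2$. Bounded geometry makes the Sobolev and interior elliptic estimates uniform on unit balls. Fix $k\ge4$ and a smooth proper function $\varrho\ge0$ with $|d\varrho|\le1$.

Represent $e\in H^2_c(M;\mathbb Z)$ by a Hermitian line bundle $E$ trivialized outside a compact set. The spinor bundles are
$$S^+=(\Lambda^{0,0}\oplus\Lambda^{0,2})\otimes E,\qquad S^-=\Lambda^{0,1}\otimes E.$$
Write $\Phi=(\alpha,\beta)$ for a section of $S^+$. A connection $a$ on $E$ and the canonical spin$^c$ connection $A_0$ determine a spin$^c$ connection $A$, with $D_A=\sqrt2(\bar\partial_a+\bar\partial_a^*)$.

Fix a connection $a_1$ that is trivial near infinity. Let $\mathcal C(e)$ consist of the locally $L^2_k$ pairs $(a,\Phi)$ such that $a-a_1$ and $\Phi-(1,0)$ are in $L^2_k$ near infinity. The gauge group is
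$$\mathcal G=\{u:M\to S^1\mid u-1\in L^2_{k+1}\}.$$
Every configuration has $\alpha\to1$ at infinity. So there are no reducibles, and $\mathcal G$ acts freely.

In the conventions of [KM2], we consider the equations
$$\tfrac12\rho(F^+_{A^t})-(\Phi\Phi^*)_0=\eta-p^0(A,\Phi),\qquad D_A\Phi=-p^1(A,\Phi).\tag{1}$$
Here $A^t$ is the determinant connection and $\eta$ is a traceless Hermitian endomorphism of $S^+$. The *standard data* are the metric $g$, $p=0$, and $\eta=\frac12\rho(F^+_{A_0^t})-\operatorname{diag}(\frac12,-\frac12)$. For these data, (1) becomes
$$\bar\partial_a\alpha+\bar\partial_a^*\beta=0,\qquad F_a^{0,2}=\tfrac12\bar\alpha\beta,\qquad i\Lambda F_a=\tfrac12(1-|\alpha|^2+|\beta|^2),\tag{2}$$
where $\Lambda$ is contraction with $\omega$. For $e=0$, the *canonical solution* is $(a,\alpha,\beta)=(0,1,0)$.

*Deformed data* are obtained by changing $g$ and $\eta$ on a compact set. When the metric changes, we identify the spinor bundles in the usual way and keep $A^t=A_0^t\otimes a^2$.

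For §6 only, we also allow a term $p=h(t)\hat{\mathfrak q}$ on a compact product cylinder $I\times Y$. Here $h$ is a cutoff and $\mathfrak q$ is a tame perturbation [KM2, Definition 10.5.1]. Such a term has compact linearization and satisfies
$$\|p(A,\Phi)\|_{L^2}\le C(1+\|\Phi\|_{L^2(I\times Y)}).\tag{3}$$

### Linear theory

**Lemma 2.1.** *For standard data, the gauge-fixed linearization at the canonical solution is an isomorphism $L^2_k\to L^2_{k-1}$. For any deformed data and any configuration in $\mathcal C(e)$, it is Fredholm. Its index $d(e)$ depends only on $e$, and $d(0)=0$.*

*Proof.* Write the variation as $\dot a$ and $\phi=(\dot\alpha,\dot\beta)$. Put $b=\dot a^{0,1}$ and $\mathsf D=\bar\partial+\bar\partial^*$. The linearization of (2), together with the gauge condition, is
$$\mathsf D\phi+b=0,\qquad \bar\partial b+N\bar b=\tfrac12\dot\beta,\qquad i\Lambda d\dot a=-\operatorname{Re}\dot\alpha,\qquad d^*\dot a=i\operatorname{Im}\dot\alpha .$$
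Since $2\bar\partial^*b=d^*\dot a-i\Lambda d\dot a$, the operator is identified with $P(\phi,b)+(0,N\bar b)$, where
$$P(\phi,b)=(\mathsf D\phi+b,\ \mathsf Db-\tfrac12\phi).$$
Composing $P$ on either side with $(\phi,b)\mapsto(\mathsf D\phi-b,\mathsf Db+\frac12\phi)$ gives $\mathsf D^2+\frac12$. So $P$ is invertible. Give the target the squared norm $\|x\|^2+2\|y\|^2$. The cross terms cancel, and
$$\|P(\phi,b)\|^2=\|\mathsf D\phi\|^2+2\|\mathsf Db\|^2+\|b\|^2+\tfrac12\|\phi\|^2.$$
The term $(0,N\bar b)$ therefore has norm at most $\frac{\sqrt2}4\|P(\phi,b)\|$. Hence the full operator is invertible $L^2_1\to L^2$, and by elliptic regularity also $L^2_k\to L^2_{k-1}$.

In general, the linearization differs from this operator near infinity by a zeroth-order term with $L^2_k$ coefficients, which is compact. Patching the inverse at infinity to an interior parametrix shows that it is Fredholm. The index is constant because the space of data and configurations is connected. ∎

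The operator $\Delta+|\Phi|^2$ on functions is invertible, because $|\Phi|\to1$ at infinity. This gives the usual slices for $\mathcal G$.

The standard transversality argument also applies. If $\eta$ is allowed to vary on a fixed ball, an element of the cokernel vanishes on that ball, and then everywhere by unique continuation. (For the cylinder terms, see [KM2, §§7.1, 10.8].) Thus generic data, and generic paths of data, give regular moduli spaces.

## 3. Compactness

Hypothesis (H) enters through the following lemma.

**Lemma 3.1.** *For each compact $U\subset M$, there is a closed two-form $\theta$ that vanishes near $U$ and equals $\omega$ outside a compact set.*

*Proof.* Let $U'$ be a compact domain containing $U$ in its interior. By Poincaré duality, the annihilator of the image of $H^2_c(M;\mathbb R)\to H^2(U';\mathbb R)$ consists of the classes in $H_2(U';\mathbb R)$ that intersect all of $H_2(M;\mathbb R)$ trivially. By (H), $[\omega]$ vanishes on these classes. So $[\omega|_{U'}]$ lies in the image.

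Write $\omega=\sigma+d\lambda$ on $U'$, with $\sigma$ closed and compactly supported on $M$. Take $\theta=\omega-\sigma-d(\kappa\lambda)$, where $\kappa$ is a cutoff supported in $U'$ and equal to $1$ near $U$. ∎

### Energy outside a compact set

For any configuration define
$$\mathcal E=|\nabla_a\alpha|^2+(1-|\alpha|^2)^2+|\beta|^2,\qquad \tau=\operatorname{Im}(\bar\alpha\nabla_a\alpha).$$
We use the vorticity form familiar from Ginzburg–Landau theory,
$$\mu=iF_a+d\tau=(1-|\alpha|^2)\,iF_a+\operatorname{Im}(\overline{\nabla_a\alpha}\wedge\nabla_a\alpha).$$
Both $\mathcal E$ and $\mu$ are integrable. Where $|\alpha|\ge\frac12$, a computation in the gauge $\alpha>0$ gives
$$\mu=d\nu,\qquad \nu=(1-|\alpha|^{-2})\tau,\qquad|\nu|\le\mathcal E.\tag{4}$$

For every bounded closed two-form $\theta$,
$$\int_M\mu\wedge\theta=2\pi\, e\cdot[\theta].\tag{5}$$
To see this, let $\zeta$ be a cutoff equal to $1$ near infinity and supported where $|\alpha|\geq\frac12$. Then $\mu-d(\zeta\nu)$ is $i$ times the curvature of the connection $a-i(\tau-\zeta\nu)$, for which $\alpha/|\alpha|$ is parallel near infinity. It is therefore a compactly supported representative of $2\pi e$. Also $\int d(\zeta\nu)\wedge\theta=0$, because $M$ is complete and both $\zeta\nu$ and $d(\zeta\nu)$ are integrable.

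Let $L$ be a compact set outside which $E$ and $a_1$ are trivialized. An *$L$-solution* is an element of $\mathcal C(e)$ that satisfies (2) outside $L$. Nothing is required on $L$.

Suppose $\chi:M\to[0,1]$ vanishes near $L$ and equals $1$ near infinity. We claim that every $L$-solution satisfies
$$\tfrac14\int\chi\,\mathcal E\le\int\chi\,\mu\wedge\omega+\int|d\chi|\,\mathcal E.\tag{6}$$
Indeed, pointwise,
$$\Lambda\mu=(1-|\alpha|^2)\,i\Lambda F_a+|\nabla_a\alpha|^2-2|\bar\partial_a\alpha|^2.$$
The Dirac equation and the identity $\bar\partial_a\bar\partial_a\alpha=F_a^{0,2}\alpha+N\partial_a\alpha$ give
$$-\int\chi|\bar\partial_a\alpha|^2=\int\chi\Big(\tfrac12|\alpha|^2|\beta|^2+\operatorname{Re}\langle N\partial_a\alpha,\beta\rangle\Big)+\operatorname{Re}\int\langle\bar\partial\chi\wedge\bar\partial_a\alpha,\beta\rangle.$$
Combining these with (2), we obtain
$$\begin{aligned}\int\chi\,\mu\wedge\omega={}&\int\chi\Big(|\nabla_a\alpha|^2+\tfrac12(1-|\alpha|^2)^2+\tfrac12(1+|\alpha|^2)|\beta|^2+2\operatorname{Re}\langle N\partial_a\alpha,\beta\rangle\Big)\\&+2\operatorname{Re}\int\langle\bar\partial\chi\wedge\bar\partial_a\alpha,\beta\rangle.\end{aligned}$$
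Since $|N|\le\frac14$, this proves (6). If (2) holds everywhere, we may take $\chi=1$.

Now fix such a $\chi$ that vanishes on the unit neighbourhood of $L$. Fix also a compact domain $L'$ outside which $\chi=1$.

**Lemma 3.2.** *Let $\theta$ be a closed two-form equal to $\omega$ outside $L$. There is a constant $C$ such that every $L$-solution in $\mathcal C(e)$ satisfies the following.*

*(a) If $B(x,1)\cap L=\emptyset$, then $|\Phi|\le C$ on $B(x,\frac12)$ and $\int_{B(x,1/2)}\mathcal E\le C$.*

*(b) $\displaystyle\int_{M\setminus L'}(\mathcal E+|F_a^+|^2)\le C+C\|F_a\|_{L^2(L'\cap\operatorname{supp}\theta)}$.*

*Proof.* Outside $L$, the Weitzenböck formula gives
$$\Delta|\Phi|^2+2|\nabla_A\Phi|^2+|\Phi|^4\le C|\Phi|^2,\tag{7}$$
where $\Delta=d^*d$. Multiply by $\kappa^4$, for a cutoff $\kappa$ on the unit ball, and integrate:
$$\int\kappa^4(2|\nabla_A\Phi|^2+|\Phi|^4)\le C\int\kappa^2|\Phi|^2\le C\Big(\int\kappa^4|\Phi|^4\Big)^{1/2}.$$
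This bounds the left side. The mean value inequality for (7) then bounds $|\Phi|$, proving (a).

By (5) and Stokes' theorem,
$$\int\chi\,\mu\wedge\omega=2\pi\,e\cdot[\theta]-\int(1-\chi)\,iF_a\wedge\theta-\int d\chi\wedge\tau\wedge\theta .$$
Part (a) bounds the last term and also $\int|d\chi|\mathcal E$. Together with (2), it gives $|F_a^+|^2\le C\mathcal E$ outside $L'$. Now (b) follows from (6). ∎

### The total energy

We treat two cases together.

1. $Z=M$. In this case put $\mathcal L=0$.
2. $Z=M\setminus\operatorname{int}W$, where $W$ is a compact domain bounded by a rational homology sphere $Y$. Here $e=0$ and the metric is a product near $Y$. Choose $a_1$ so that its determinant connection is flat near $Y$. Let $\mathcal L$ be the Chern–Simons–Dirac functional of the restriction of the configuration to $Y$, with this reference connection.

Take $\theta=\omega$ in the first case. In the second, take $\theta$ vanishing near $W$, as in Lemma 3.1. Choose $L$ to contain the deformation region, the support of $\theta-\omega$, and $W$ if present. A solution on $Z$ then extends to an $L$-solution.

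**Lemma 3.3.** *There are constants $c,C>0$, uniform on compact families of deformed data, such that every solution on $Z$ satisfies*
$$c\Big(\int_Z|F_a|^2+\int_{Z\cap L'}(|\nabla_A\Phi|^2+|\Phi|^4)+\int_{Z\setminus L'}\mathcal E\Big)\le C+\mathcal L.$$

*Proof.* Put $f=d(a-a_1)$ and $\Psi=\psi\Phi$, where $\psi$ is a compactly supported cutoff equal to $1$ on $L'$. Let $s$ be the scalar curvature. Stokes' theorem for $f\wedge f$ and the Weitzenböck formula give the usual energy identity [KM2, §4.5]:
$$2\mathcal L=\|f\|^2-2\|f^+\|^2+\int_Z\Big(|\nabla_A\Psi|^2+\tfrac s4|\Psi|^2+\tfrac12\langle\rho(F^+_{A^t})\Psi,\Psi\rangle-|D_A\Psi|^2\Big).\tag{8}$$
On $Z\cap L'$, use
$$-2|f^+|^2+\langle\rho(f^+)\Phi,\Phi\rangle=\tfrac14|\Phi|^4-|\rho(f^+)-(\Phi\Phi^*)_0|^2 .$$
By (1) and (3), the terms of (8) other than $\|f\|^2$ contribute at least
$$\int_{Z\cap L'}\big(|\nabla_A\Phi|^2+\tfrac18|\Phi|^4\big)-C$$
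on this region. By Lemma 3.2, they contribute at least $-C-C\|f\|$ outside $L'$. The linear term is absorbed by $\|f\|^2$. Lemma 3.2(b) then bounds the integral of $\mathcal E$. ∎

### No energy escapes

**Proposition 3.4.** *Let $\gamma_n=(a_n,\alpha_n,\beta_n)\in\mathcal C(e)$ be $L$-solutions with $\int_{M\setminus L'}(\mathcal E_n+|F_{a_n}|^2)$ bounded. After passing to a subsequence, there is a compact set $U'$ outside which $|\alpha_n|\ge\frac12$. In the gauge $\alpha_n>0$, the triples $(a_n,\alpha_n-1,\beta_n)$ converge in $L^2_k(M\setminus U')$.*

*If the $\gamma_n$ also converge modulo gauge on a compact neighbourhood of $U'$, then they converge in $\mathcal C(e)/\mathcal G$. The same holds for their restrictions to $Z$.*

*Proof.* **Step 1: local limits.** On unit balls far from $L'$, the spinors are uniformly bounded and the curvatures are bounded in $L^2$. Coulomb gauge and elliptic bootstrapping give uniform bounds on all derivatives on smaller balls.

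Pass to a subsequence such that $|\alpha_n|^2$ and $\mathcal E_n$ converge locally uniformly outside a compact set, to functions $w$ and $\mathcal E_\infty$. By Fatou's lemma, $\mathcal E_\infty$ is integrable. The function $w$ has bounded gradient and $(1-w)^2\le\mathcal E_\infty$. Hence $w\to1$ at infinity. Choose a compact $U\supset L'$ outside which $w\ge\frac34$.

**Step 2: uniformly small tails.** By Lemma 3.1, choose a closed form $\theta'$ that vanishes near $U$ and equals $\omega$ near infinity. The class $e$ is supported in $U$. So (5) gives $\int\mu_n\wedge\theta'=0$ for all $n$.

Let $\chi_R$ be a cutoff that vanishes on $\{\varrho\le R\}$, equals $1$ on $\{\varrho\ge R+2\}$, and has $|d\chi_R|\le1$. Take $R$ so large that $\theta'=\omega$ on its support.

The form $(1-\chi_R)\theta'$ has compact support disjoint from $U$. For fixed $R$ and large $n$, we therefore have $|\alpha_n|\ge\frac12$ on this support. By (4),
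$$\int\chi_R\,\mu_n\wedge\omega=-\int(1-\chi_R)\,d\nu_n\wedge\theta'=-\int d\chi_R\wedge\nu_n\wedge\omega .$$
Combining this with (6) and $|\nu_n|\le\mathcal E_n$ gives
$$\limsup_{n\to\infty}\int_{\varrho\ge R+2}\mathcal E_n\le C\int_{R\le\varrho\le R+2}\mathcal E_\infty,\tag{9}$$
with $C$ independent of $R$. The right side tends to zero as $R\to\infty$.

By the uniform gradient bound, a distant point where $|\alpha_n|<\frac12$ would contribute a definite amount to $\int\mathcal E_n$. So for all large $n$ we have $|\alpha_n|\ge\frac12$ outside one compact set $U'$.

**Step 3: Sobolev norms of the tails.** Outside $U'$, use the gauge $\alpha>0$ and omit the index $n$. Put $\phi=(\alpha-1,\beta)$ and $v=(a,\phi)$. Since $|\nabla_a\alpha|^2=|d\alpha|^2+\alpha^2|a|^2$, we have $|v|^2\le4\mathcal E$. After enlarging $U'$, all derivatives of $v$ are uniformly bounded by Step 1.

The equations give $D_{A_0}\phi=-\rho(a)\Phi$. They also express $d^+a$ linearly in $\phi$, with coefficients whose derivatives are all bounded.

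To control $d^*a$, apply $\bar\partial_a^*$ to the Dirac equation and use $2\bar\partial_a^*\bar\partial_a\alpha=\nabla_a^*\nabla_a\alpha-i\Lambda F_a\,\alpha$. The imaginary part of the result is
$$\alpha\,d^*a=2g(a,d\alpha)-2i\operatorname{Im}\big((\bar\partial_a\bar\partial_a)^*\beta\big).$$
The operator $\bar\partial_a\bar\partial_a=F_a^{0,2}+N\partial_a$ has order one. Interior estimates on successively smaller balls therefore give
$$\|\phi\|_{L^2_{m+1}}\le C\|v\|_{L^2_m},\qquad\|a\|_{L^2_{m+1}}\le C\big(\|v\|_{L^2_m}+\|\phi\|_{L^2_{m+1}}\big).$$
Iterate, square, and sum over a cover by balls of bounded multiplicity. This gives
$$\|v\|^2_{L^2_k(\varrho\ge R+3)}\le C\int_{\varrho\ge R+2}\mathcal E.$$
With (9) and the local bounds, this yields a subsequence converging in $L^2_k(M\setminus U')$.

**Step 4: matching the gauges.** Suppose that $u_n\gamma_n$ converges on a compact neighbourhood of $U'$. On the overlap with the exterior, the phases $u_n\alpha_n/|\alpha_n|$ converge in $L^2_{k+1}$, because they relate two convergent sequences of configurations. Multiplying $u_n$ by gauge transformations tending to $1$, we may make these phases independent of $n\geq n_0$ near the outer boundary.

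Replace $u_n$ by $u_{n_0}^{-1}u_n$. Near that boundary we now have
$$u_n\,\alpha_n/|\alpha_n|=\alpha_{n_0}/|\alpha_{n_0}|.$$
This formula extends $u_n$ over the exterior. The extension has $u_n-1\in L^2_k$, and $u_n^{-1}du_n\in L^2_k$ by Step 3. So $u_n\in\mathcal G$, and $u_n\gamma_n$ converges globally. The argument is the same on $Z$. ∎

## 4. Proof of Theorem A

Consider a sequence of solutions in $\mathcal C(e)$ for a compact family of deformed data. Lemma 3.3 bounds their energy. The local compactness theorem [KM2, Theorems 5.1.1, 10.7.1 and 24.5.2] says that solutions of bounded energy on a compact region have a subsequence converging modulo gauge on interior subdomains. Proposition 3.4 upgrades this to convergence in $\mathcal C(e)/\mathcal G$. Thus the moduli spaces are compact, including those parametrized by a path of data.

If $d(e)=0$, define $SW_M(e)$ to be the number of solutions modulo $2$ for generic deformed data. Otherwise put $SW_M(e)=0$. A generic path between two choices of data gives a compact one-dimensional cobordism. So the count is independent of the choice.

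For standard data, (5) and (6) with $\chi=1$ give
$$\tfrac14\int_M\mathcal E\le2\pi\,e\cdot[\omega].$$
There are therefore no solutions if $e\cdot[\omega]<0$. If $e\cdot[\omega]=0$, a solution has $\beta=0$ and $\alpha$ parallel of length one. Then $e=0$, and the solution is gauge equivalent to the canonical one. That solution is regular by Lemma 2.1. Hence $SW_M(0)=1$. ∎

## 5. Theorem B for the three-sphere

Suppose that $\partial W=S^3$ and $b^+(W)>0$. We obtain a contradiction by the neck-pinching argument used for closed connected sums; compare [S].

Write $M=\widehat W\#\widehat Z$, where $\widehat W$ and $\widehat Z$ are obtained by attaching balls to $W$ and $Z$. The structure $\mathfrak s_\omega$ extends uniquely over these balls. The linear theory of §2 applies to $\widehat Z$, since it agrees with $M$ near infinity.

Choose metrics that are Euclidean on a ball of radius $2$ in each summand. Choose generic perturbations $\eta$ vanishing on these balls, with $p=0$ and standard data at infinity. There are no reducible solutions on $\widehat W$, because $b^+(\widehat W)>0$. There are none on $\widehat Z$, because of the condition at infinity. So both moduli spaces are regular.

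Excision for the index [DK, §7.1], performed within a compact set, gives
$$d(\widehat W)+d(\widehat Z)=d(0)+d(S^4)=-1.$$
Hence one of the two moduli spaces is empty.

Remove $\{|x|<\epsilon\}$ from both balls and glue by inversion, using the metric
$$\big(1+\epsilon^2\kappa(|x|)\,|x|^{-2}\big)^2|dx|^2.$$
Here $\kappa=1$ on $[0,1]$ and $\kappa=0$ beyond $\frac32$. Since $|x|^{-2}$ is harmonic, the scalar curvature is bounded independently of $\epsilon$. So is the volume of the neck. This gives deformed data on $M$. By Theorem A, there is a solution in $\mathcal C(0)$ for every small $\epsilon$.

Inequality (7) now holds on all of $M$ with a uniform constant, and $|\Phi|\to1$ at infinity. The maximum principle therefore bounds $|\Phi|$ uniformly.

Choose $a_1$ with flat determinant on the neck, and choose $\theta$ vanishing on the neck. For $f=d(a-a_1)$, equation (1) bounds $\|f^+\|_{L^2(L')}$ uniformly. Since $\int f\wedge f=0$, Lemma 3.2(b) gives
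$$\|f\|^2=2\|f^+\|^2\le C+C\|f\|,$$
with $C$ independent of $\epsilon$.

Let $\epsilon\to0$. Local compactness and Proposition 3.4 give limiting solutions on both punctured summands. The one on $\widehat Z$ has the prescribed asymptotics and relative spin$^c$ structure.

Near each puncture, the spinor is bounded and the curvature is in $L^2$. Such a singularity is removable. Indeed, a point in dimension four has cutoff functions whose gradients tend to zero in $L^2$, so the curvature is closed as a distribution. The punctured ball is simply connected, so the connection is gauge equivalent to an $L^2_1$ connection in Coulomb gauge on the ball. The equations hold weakly across the puncture, and elliptic regularity gives a smooth extension.

Both moduli spaces are therefore non-empty, a contradiction. ∎

## 6. Theorem B in general

Put $\mathfrak t=\mathfrak s_\omega|_Y$ and suppose that $HF_{\rm red}(Y,\mathfrak t)=0$. The isomorphism between Heegaard Floer and monopole Floer homology [KLT] then says that
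$$j_*:\check{HM}(Y,\mathfrak t)\to\widehat{HM}(Y,\mathfrak t)$$
is zero. We will express $SW_M(0)$ through $j_*$. The scheme is that of [KMOS, §6] for conical ends, with §§2–3 supplying the analysis on our end.

### Facts about cylinders

Fix a metric on $Y$ and an admissible perturbation $\mathfrak q$ [KM2, §22.1]. Take $\mathfrak q$ to be the gradient of a uniformly convergent sum of cylinder functions, so that the perturbed functional $\mathcal L_{\mathfrak q}$ differs from $\mathcal L$ by a bounded function. Take it small enough that, as in the unperturbed case, there is just one reducible critical point before blowing up. The functional $\mathcal L_{\mathfrak q}$ is gauge invariant and non-increasing along solutions on cylinders.

We use three facts from [KM2]. They concern only $Y$ and cylinders over $Y$.

**(F1) The complexes** [KM2, §§14.4–14.6, 22]. The critical points in the blow-up are irreducible, boundary-stable or boundary-unstable. Call these types $o,s,u$. They have a relative integer grading $\operatorname{gr}$, with finitely many points in each degree. Irreducible trajectories from $\mathfrak a$ to $\mathfrak b$ form a regular space of dimension $\operatorname{gr}\mathfrak a-\operatorname{gr}\mathfrak b$. An irreducible solution can tend only to types $o,s$ at $+\infty$, and only to types $o,u$ at $-\infty$.

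In our situation the reducible critical points form a single tower. Points of the same reducible type differ in grading by an even number, all the operators counting reducible trajectories vanish, and every non-constant trajectory lowers $\operatorname{gr}$ by at least one. Thus, on $\check C=C^o\oplus C^s$ and $\hat C=C^o\oplus C^u$,
$$\check\partial(x,y)=(\partial^o_ox,\partial^o_sx),\qquad\hat\partial(x,y)=(\partial^o_ox+\partial^u_oy,0),\qquad j(x,y)=(x,0).$$
A superscript gives the type of the source and a subscript the type of the target.

**(F2) Breaking** [KM2, §§16, 24.6, 26.1]. Consider solutions on cylinders of growing length, or on half-cylinders with a fixed limit. Suppose that the drop of $\mathcal L_{\mathfrak q}$ is bounded, and that near each finite end they converge to an irreducible solution. Then a subsequence converges to a broken trajectory in the blow-up.

**(F3) The gluing model** [KM2, Theorem 18.2.1]. Let $\mathfrak b$ be a non-degenerate irreducible critical point. For large $T$, the solutions on $[-T,T]\times Y$ near $\mathfrak b$ are parametrized, modulo gauge, by a fixed Hilbert ball. As $T\to\infty$, their boundary-value maps converge in $C^\infty_{\rm loc}$ to a parametrization of the product of the local stable and unstable manifolds of $\mathfrak b$.

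### The two sides

Choose a metric that is a product near $Y$, and let $\eta$ vanish there. Form
$$W^*=W\cup([0,\infty)\times Y),\qquad Z^*=((-\infty,0]\times Y)\cup Z,$$
$$M_T=W\cup([-T,T]\times Y)\cup Z.$$
Use $\hat{\mathfrak q}$ on the cylinders, cut off in collars of $\partial W$ and $\partial Z$. Each $M_T$ is $M$ with deformed data.

We can arrange that $W^*$ has no reducible solution asymptotic to a critical point. Since $b^+(W)>0$, there is a closed two-form $\sigma$, supported in $W$ away from the collar, with $\|\sigma^+\|>\|\sigma^-\|$. Take $\eta$ close to $\rho(ir\sigma^+)$. For a reducible solution, (1) and (3) give
$$\|f^+-ir\sigma^+\|_{L^2(W)}\le C.$$
On $W$, identity (8) holds with $-2\mathcal L$ on the left. Monotonicity on the end bounds $\mathcal L$ below, so $\|f^-\|^2\le\|f^+\|^2+C$. Since $f$ is exact, $\int_W f\wedge\sigma=0$. Therefore
$$r\|\sigma^+\|^2\le r\|\sigma^+\|\,\|\sigma^-\|+C,$$
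with $C$ independent of $r$. This is impossible for large $r$. Fix such an $r$.

Let $\mathcal M(W^*,\mathfrak a)$ and $\mathcal M(\mathfrak a,Z^*)$ be the moduli spaces with limit $\mathfrak a$ on the cylindrical end. On the symplectic end of $Z^*$, impose the conditions of §2 with $e=0$. All these solutions are irreducible.

Patching the cylindrical parametrix of [KM2, §24.4] to the inverse in Lemma 2.1 shows that the problem on $Z^*$ is Fredholm. Small generic changes of $\eta$ on a ball in each side make all these spaces regular. By additivity of the index and $d(0)=0$, we can normalize the grading so that
$$\dim\mathcal M(W^*,\mathfrak a)=-\operatorname{gr}\mathfrak a,\qquad\dim\mathcal M(\mathfrak a,Z^*)=\operatorname{gr}\mathfrak a.\tag{10}$$

*Compactness up to breaking.* Lemma 3.3 bounds $\mathcal L$ below at $\partial Z$. The same computation on the compact manifold $W$ bounds it above at $\partial W$. By monotonicity, $\mathcal L_{\mathfrak q}$ is therefore bounded above and below along the neck of $M_T$, uniformly in $T$. The same holds on $W^*$ and $Z^*$ for a fixed limit.

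Lemma 3.3 and its counterpart on $W$ now bound the energy on each side, extended by any fixed finite cylinder. Local compactness and Proposition 3.4 give convergent subsequences there, with no loss on the symplectic end. The limits are irreducible. By (F2), the only remaining non-compactness is breaking on the cylinder.

*Gluing.* We need to glue only at a single irreducible critical point $\mathfrak b$. Given an isolated regular broken solution, truncate its two components at slices close to $\mathfrak b$. Nearby solutions on the truncated pieces form Hilbert manifolds, with smooth restriction maps to the configuration space of $Y$. For a piece containing $Z$, this follows as in [KM2, §24.3], using Lemma 2.1 for the parametrix at infinity. For a component that is a trajectory, we fix its translation.

Nearby glued solutions are the fibre product of these restriction maps with the boundary-value map in (F3). At $T=\infty$, regularity says that this fibre product is a single transverse point. The implicit function theorem gives exactly one nearby solution for each large $T$, as in [KM2, §19.3].

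### The count

Define a chain and a cochain by
$$m=\sum_{\mathfrak a}\#\mathcal M(W^*,\mathfrak a)\,\mathfrak a,\qquad z=\sum_{\mathfrak a}\#\mathcal M(\mathfrak a,Z^*)\,\mathfrak a^*,$$
where both sums run over irreducible critical points of grading zero. The spaces being counted are finite, since (10) excludes breaking.

Consider a broken limit of solutions on $M_T$ as $T\to\infty$, with successive critical points $\mathfrak a_0,\dots,\mathfrak a_l$. By (10) and (F1),
$$0\ge\operatorname{gr}\mathfrak a_0\ge\operatorname{gr}\mathfrak a_l+l\ge l.$$
So $l=0$ and the grading is zero. The point $\mathfrak a_0$ is both a forward and a backward limit of irreducible solutions, so it is irreducible. Conversely, every such pair glues to a regular solution. It has class $e=0$ because $H^1(Y;\mathbb Z)=0$. Hence
$$SW_M(0)=\langle z,m\rangle.\tag{11}$$

Next let $\mathfrak b$ have type $o$ or $s$ and grading $-1$. The one-manifold $\mathcal M(W^*,\mathfrak b)$ can break only once, at a point of grading zero and type $o$ or $s$. Type $s$ is impossible: the following trajectory would be reducible, and would join two points of type $s$ whose gradings differ by one. Counting ends therefore gives
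$$\partial^o_om=0,\qquad\partial^o_sm=0.$$
The same argument applies to $\mathcal M(\mathfrak b,Z^*)$ for $\mathfrak b$ of type $o$ or $u$ and grading $1$. It gives
$$z\,\partial^o_o=0,\qquad z\,\partial^u_o=0.$$

Thus $(m,0)$ is a cycle in $\check C$, and $(z,0)$ is a cocycle on $\hat C$. By (11),
$$SW_M(0)=\big\langle[(z,0)],\,j_*[(m,0)]\big\rangle=0.$$
This contradicts Theorem A. ∎

## 7. Applications

**Proof of Theorem C.** By the closed splitting theorem recalled in §1, $b^+(X_2)=0$. Since $Y$ is a rational homology sphere,
$$H_2(X;\mathbb R)=H_2(X_1;\mathbb R)\oplus H_2(X_2;\mathbb R)$$
is an orthogonal sum of non-degenerate forms. So $X_2$ is negative definite.

By van Kampen's theorem,
$$Q:=\pi_1(X_2)/\langle\!\langle\pi_1Y\rangle\!\rangle\cong\pi_1(X)/\langle\!\langle\pi_1X_1\rangle\!\rangle .$$
Let $\pi:M\to X$ be the connected regular cover with group $Q$, with the pulled-back symplectic form. The preimage of $X_1$ is a disjoint union of copies of $X_1$ indexed by $Q$. Call one of them $W$.

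Suppose $Q$ is finite and non-trivial. Then $M$ is closed, and both $W$ and its complement have $b^+>0$. This contradicts the closed splitting theorem.

Suppose $Q$ is infinite. Then $M$ is non-compact and has bounded geometry. We check (H). Let $z\in H_2(M;\mathbb R)$ intersect every class trivially. For any $x\in H_2(M;\mathbb R)$,
$$\pi_*z\cdot\pi_*x=\sum_{q\in Q}z\cdot q_*x=0.$$
Taking $x\in H_2(W;\mathbb R)$ shows that $\pi_*z\in H_2(X_2;\mathbb R)$. Taking $x=z$ shows that $(\pi_*z)^2=0$. Since $X_2$ is negative definite, $\pi_*z=0$. Therefore $\langle\pi^*[\omega],z\rangle=0$, which is (H).

Theorem B now applies to $W\subset M$ and contradicts the assumption that $Y$ is an L-space. So $Q$ is trivial. ∎

**Proof of Corollary D.** Write $X=X_1\#X_2$. Since $b^+(X)>0$, we may assume $b^+(X_1)>0$. Theorem C with $Y=S^3$ shows that $X_2$ is simply connected and negative definite. Its intersection form is diagonal by Donaldson's theorem [D]. By Freedman's classification [F], it is homeomorphic to $S^4\#k\overline{\mathbb{CP}}{}^2$.

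If $X$ is minimal, one summand is an integral homology sphere [K, HK], and this summand must be $X_2$. Being simply connected, it is a homotopy sphere. ∎

**Proof of Corollary E.** Every weak filling embeds symplectically in a closed symplectic four-manifold [El, Et]. Write this manifold as $W\cup_YV$. Since $b^+(V)=0$ by [OS2, Theorem 1.4], we have $b^+(W)>0$. Theorem C gives the first assertion.

Now let $V$ be Liouville. Its completion has bounded geometry for a compatible metric that is conical on the end. Take the cover of the completion corresponding to the image of $\pi_1(Y)$. One component $Y_0$ of the preimage of $Y$ maps diffeomorphically to $Y$. If the cover is non-trivial, this preimage has another component as well.

In that case, remove the conical end attached along $Y_0$ and glue in $W$. The result $M$ is a connected non-compact symplectic manifold of bounded geometry. Its second real homology is the orthogonal sum of that of $W$ and that of $M\setminus W$. The form on the first summand is non-degenerate, so the radical lies in the second. Since $\omega$ is exact on $M\setminus W$, hypothesis (H) holds. This contradicts Theorem B, so the cover is trivial. ∎
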